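\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\sE{\mathsf E}
\def\sP{\mathsf P}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cY{\mathcal Y}
\def\ind{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Corr}{Corr}

\title{Temporal correlation in the (2+1)-dimensional KPZ equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A growing droplet in the KPZ class is predicted to keep a permanent memory of its early history, in every dimension. Proofs have been confined to exactly solvable models in one spatial dimension. We prove the prediction for the KPZ equation in two spatial dimensions, with noise that is white in time and smooth and of finite range in space, at every fixed coupling. Let $\sigma(t)$ be the standard deviation of the height at time $t$. Up to constant factors, the heights at distant times $r<N$ have correlation $\sigma(r)/\sigma(N)$, and at nearby times the correlation falls short of one by $\sigma(N-r)^2/\sigma(N)^2$. Both quantities decay polynomially in the corresponding ratio of times. This confirms, for this model, Singha's conjecture that the autocorrelation and growth exponents coincide, in a form that does not presuppose that they exist. No exact formula, stationary measure or unproved hypothesis is used. The proof also covers the non-integrable equation with smooth noise in one spatial dimension.
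\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Stochastic growth in two spatial dimensions}

Kardar, Parisi and Zhang \cite{KPZ} proposed
\begin{equation}\label{kpz}
\partial_t h=\tfrac12\Delta h+\tfrac12|\nabla h|^2+\beta\xi,\qquad t>0,\ x\in\R^d,
\end{equation}
as a model of a randomly growing surface. For $d=1$, exactly solvable models give a detailed picture of its universality class. For $d=2$, the case of a film growing on a substrate, no solvable model is known. Simulations indicate height fluctuations of order about $t^{0.24}$ \cite{OKG}. The rigorous fluctuation theory in $d=2$ mostly concerns limits in which $\beta$ tends to zero with the scale of observation, such as the critical stochastic heat flow \cite{CSZ}. In this paper $\beta>0$ is fixed and time tends to infinity.

\subsection{Methods in the absence of exact solvability}

\subsubsection{Multi-scale arguments}
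Alexander \cite{Alex} showed how to bound nonrandom fluctuations by means of concentration. Basu, Sidoravicius and Sly \cite{BSS} developed an induction on scales for concentration at the scale of the standard deviation in rotationally invariant planar first-passage percolation, which corresponds to $d=1$. Their scheme needs a polynomial lower bound on the variance, and planarity supplies it. Armstrong and Bou-Rabee \cite{AB} obtained a power improvement of the upper bound on the variance in all dimensions.

\subsubsection{Lower bounds on the variance}
The method of Wehr and Aizenman \cite{WA} and Newman and Piza \cite{NP} gives variance at least of order $t/w^d$ for a polymer of length $t$ and width $w$. Since $w$ is at least diffusive, this yields no growth when $d=2$. To our knowledge no polynomial lower bound has been published in that dimension.

\subsubsection{Fractional moments}
Comets and Vargas \cite{CV} and Lacoin \cite{Lac} combined fractional moments with coarse graining to prove very strong disorder for lattice polymers in $d=1$ and $d=2$, respectively. Junk and Lacoin \cite{JL} proved that strong and very strong disorder are equivalent. They exploit the many opportunities that a long polymer has to meet a rare, very favorable region.

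\subsection{Time correlation problem}

Kallabis and Krug \cite{KK} conjectured the rate at which a flat interface forgets its past. For radial growth, Singha \cite{Singha} conjectured that the correlation between the heights at times $r\ll N$ is of order $(r/N)^\theta$, where $\theta$ is the growth exponent. The covariance then does not decay at all as $N\to\infty$. This persistent memory, also called ergodicity breaking \cite{DLT}, was observed for $d=1$ in the experiments of Takeuchi and Sano \cite{TS}. See \cite{CTFO} for simulations that include $d=2$.

\subsubsection{Earlier rigorous results}
Ferrari and Spohn \cite{FS} made precise conjectures for $d=1$. For droplet initial data these were proved for exponential last-passage percolation by Basu and Ganguly \cite{BG} and Ferrari and Occelli \cite{FO}. Corwin, Ghosal and Hammond \cite{CGH} treated the white noise KPZ equation, and Basu, Sepp\"al\"ainen and Shen \cite{BSeSh} the inverse-gamma polymer. Other initial data are studied in \cite{BGZ,BS,FO}.

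Our starting point is \cite{BSeSh}. There the use of solvability is reduced to one-point estimates derived from an explicit stationary measure, and the extension to non-integrable models is named as the long-term aim.

\subsubsection{This work: temporal correlation in two spatial dimensions}
We prove the counterparts of both main theorems of \cite{BSeSh} for \eqref{kpz} in $d\le2$. The unknown standard deviation $\sigma(t)$ takes the place of $t^{1/3}$.

The one-point estimates have to be built from scratch. We define a scale $Q(t)$ that controls the right tail of the free energy and a larger scale $\Gamma(t)$ that controls all its fluctuations. They are comparable if $Q$ grows by a power between any two times. Suppose instead that $Q$ stays nearly constant over a long range of times. A renewal argument then shows that the expected free energy lies many multiples of $Q$ below its linear approximation. By Gaussian convexity, very few starting points escape this deficit. A long polymer must pass through such points, so the noise in its future reveals much about its position. This improves the bound of \cite{WA,NP} by a power. That bound is exactly borderline in $d=2$, so the variance grows polynomially over the range in question, which is a contradiction.

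Several ingredients are borrowed. The step-back argument and the reduction of nearby correlations to variance estimates follow \cite{BG,BSeSh}. The comparison of scales follows the ideas of \cite{Alex,CV,BSS}, and the convexity theorem is Chen's \cite{Chen}. The renewal argument is inspired by \cite{JL}. For distant times we obtain the lower bound from positive association and a right tail estimate, in the spirit of \cite{CGH}, so that no barrier event is needed.

\subsection{Organization of the paper}

Section \ref{s:main} defines the model and states the results. Section \ref{s:prelim} lists the free energy estimates, and Section \ref{s:local} derives local estimates from them. Sections \ref{s:pf1} and \ref{s:pf2} prove the two correlation theorems. The main free energy estimates are proved in Sections \ref{s:tail} and \ref{s:growth}, and the more routine ones in Appendix \ref{s:app}. These last three parts do not use Sections \ref{s:local}--\ref{s:pf2}.

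\section{Main results}\label{s:main}

Fix $\beta>0$ and a smooth, compactly supported function $\varphi\ge0$ on $\R^d$ that is not identically zero. Let $\eta$ be white noise on $\R\times\R^d$ and let $p_t$ be the standard heat kernel. For a continuous path $\gamma$ put
\[
H_{s,t}(\gamma)=\beta\int_s^t\!\!\int\varphi(\gamma_u-z)\,\eta(du,dz)-\tfrac12\beta^2\|\varphi\|_2^2(t-s).
\]
The \emph{point-to-point partition function} is
\[
\mathcal Z_{s,t}(x,y)=p_{t-s}(y-x)\,\mathbf E\big[e^{H_{s,t}(\gamma)}\big],
\]
where $\mathbf E$ averages over a Brownian bridge from $(s,x)$ to $(t,y)$. Up to a deterministic linear function of time, $\log\mathcal Z_{0,t}(0,x)$ is the Cole--Hopf solution of \eqref{kpz} with droplet (narrow wedge) initial data and noise $\xi(t,x)=\int\varphi(x-z)\eta(t,dz)$. Set
\[
h_t=\log\mathcal Z_{0,t}(0,0),\qquad \sigma(t)^2=\Var h_t,\qquad
\Lambda=\lim_{t\to\infty}\frac1t\,\E\log\int\mathcal Z_{0,t}(0,y)\,dy .
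\]
In the following statements $d\in\{1,2\}$, and all constants depend only on $d$, $\beta$ and $\varphi$.

\begin{theorem}\label{t:near}
There are positive constants $c,C,c_0$ such that for $N/2\le r\le N-c_0$,
\[
1-C\,\frac{\sigma(N-r)^2}{\sigma(N)^2}\le\Corr(h_r,h_N)\le1-c\,\frac{\sigma(N-r)^2}{\sigma(N)^2}.
\]
\end{theorem}

\begin{theorem}\label{t:far}
There are positive constants $c,C,c_0$ such that for $c_0\le r\le N/2$,
\[
c\,\frac{\sigma(r)}{\sigma(N)}\le\Corr(h_r,h_N)\le C\,\frac{\sigma(r)}{\sigma(N)}.
\]
\end{theorem}

The ratios in these bounds are controlled by the next result.

\begin{theorem}\label{t:sigma}
There are positive constants $\chi,c,C,c_0$ such that for $c_0\le s\le t$,
\[
c\Big(\frac ts\Big)^{\chi}\le\frac{\sigma(t)}{\sigma(s)}\le C\Big(\frac ts\Big)^{1/2}
\qquad\text{and}\qquad
\E\exp\Big(\frac{|h_t-\Lambda t|}{C\sigma(t)}\Big)\le C.
\]
\end{theorem}

Together the three theorems give persistent memory and aging.

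\begin{corollary}
For $c_0\le r\le N/2$ we have $c\Var h_r\le\Cov(h_r,h_N)\le C\Var h_r$, and
\[
c\Big(\frac rN\Big)^{1/2}\le\Corr(h_r,h_N)\le C\Big(\frac rN\Big)^{\chi},\qquad
c\,\frac rN\le1-\Corr(h_{N-r},h_N)\le C\Big(\frac rN\Big)^{2\chi}.
\]
\end{corollary}

We do not prove that $\log\sigma(t)/\log t$ converges. If it does, Theorem \ref{t:far} says that $-\log\Corr(h_r,h_N)/\log N$ has the same limit for each $r\ge c_0$, as Singha conjectured. For $d\ge3$ we obtain only a conditional result, stated in Remark \ref{r:highd}.

\section{Preliminaries on the polymer model}\label{s:prelim}

\subsection{Notation}

Positive constants $c,C$ may change at each occurrence. They depend only on $d,\beta,\varphi$ unless more is indicated. We write $\cF_{s,t}$ for the $\sigma$-algebra of the noise in $[s,t]\times\R^d$. Define
\[
Z_{s,t}=e^{-\Lambda(t-s)}\mathcal Z_{s,t},\qquad
F_{s,t}(x,y)=\log\frac{Z_{s,t}(x,y)}{p_{t-s}(y-x)},\qquad
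G_{s,t}(x)=\log\int Z_{s,t}(x,y)\,dy,
\]
with $G_{s,s}=0$. Abbreviate $F_t=F_{0,t}(0,0)$ and $G_t=G_{0,t}(0)$. Since $h_t-F_t$ is deterministic, we may compute correlations with $F_t$. The \emph{nonrandom fluctuation} is $D(t)=-\E G_t$.

Given a horizon $T$, the \emph{polymer measure} $\langle\cdot\rangle$ is Wiener measure from the origin, tilted by $e^{H_{0,T}}$ and normalized. We denote the joint law of the noise and the polymer path $\gamma$ by $\sP$, and its expectation by $\sE$.

\subsection{Symmetry, monotonicity and convexity}

We use the following properties throughout.

\begin{enumerate}
\item[(P1)] The kernels $Z_{s,t}$ satisfy the Chapman--Kolmogorov equation and are independent over non-overlapping time intervals. Their joint law is invariant under translations and time reversal.

\item[(P2)] \emph{Shear invariance.} For a deterministic continuous path $\phi$, the noise $\eta(du,\phi_u+dz)$ is again white. In particular $F_{s,t}(x_0+\cdot,y_0+\cdot)$ has the law of $F_{0,t-s}(\cdot,\cdot)$ for all $x_0,y_0$.

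\item[(P3)] The free energies are increasing in $\eta$, because $\varphi\ge0$. By the Harris--FKG inequality, square-integrable increasing functions of $\eta$ have nonnegative covariance. This remains true conditionally on any $\cF_{s,t}$.

\item[(P4)] Put $\psi_X(\lambda)=\lambda^{-1}\log\E e^{\lambda X}$ and $\psi_X(0)=\E X$. This function is nondecreasing. If $X$ is a convex function of a Gaussian vector and has all exponential moments, then $\psi_X$ is convex on $\R$ \cite[Theorem 1]{Chen}. The same holds for $X=F_t$ and $X=G_t$, which are convex in $\eta$: condition on the first $n$ coordinates of $\eta$ in an orthonormal basis and let $n\to\infty$.

\item[(P5)] For all $p,K\ge1$ we have $\sup_{t\le K}\E\sup_{|x|,|y|\le K}e^{p|F_{0,t}(x,y)|}<\infty$. To see this, write the bridge as its chord plus a bridge $B$ from $0$ to $0$. For fixed $B$, the energy $H_{0,t}$ is a smooth Gaussian field in $(x,y)$, and the variances of its derivatives are bounded uniformly in $B$ and $t$. Sobolev's inequality bounds $\E e^{p\sup|H_{0,t}|}$, and Jensen's inequality in $B$ gives the claim.
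\end{enumerate}

We also often use that $x\mapsto x^\lambda$ is concave and subadditive for $0<\lambda\le1$.

\subsection{Two fluctuation scales}

By Jensen's inequality and (P1), $\psi_{G_t}(\lambda)$ is superadditive in $t$ for $0\le\lambda\le1$. Thus $\Lambda$ exists and is at most $0$, the function $D$ is subadditive, and $0\le D(t)\le Ct$. Moreover
\[
g(\lambda):=\lim_{t\to\infty}\frac1t\log\E e^{\lambda G_t}=\sup_{t>0}\frac1t\log\E e^{\lambda G_t},\qquad 0<\lambda\le1,
\]
exists, and $g(1)=-\Lambda$. Extended by $0$ at $\lambda=0$, the function $g(\lambda)/\lambda$ is a supremum of continuous convex functions on $[0,1]$, so it is convex and continuous. Hence $g$ is continuous and nonnegative, and $g(\lambda)/\lambda^2$ is nondecreasing. Jensen's inequality and (P2) give
\begin{equation}\label{mom}
\E e^{\lambda F_t}\le\E e^{\lambda G_t}\le e^{tg(\lambda)}.
\end{equation}

If $\Lambda<0$, fix $\lambda_0\in(0,1)$ with $0<g(\lambda_0)\le1$ and put $t_0=1/g(\lambda_0)$. If $\Lambda=0$, put $\lambda_0=1/2$. Define
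\[
Q(t)=\min\{q\ge1/\lambda_0:\ t\,g(1/q)\le1\},\qquad w(t)=\sqrt{tQ(t)}.
\]
Then $Q$ is continuous, and
\begin{equation}\label{Qreg}
1<Q(t)\le Q(Kt)\le\sqrt K\,Q(t)\qquad\text{for }K\ge1.
\end{equation}
If $\Lambda<0$ and $t\ge t_0$, then $tg(1/Q(t))=1$. For $X=F_t$ or $X=G_t$, midpoint convexity and \eqref{mom} give
\begin{equation}\label{conv}
\psi_X(\lambda)\le\frac12\E X+\frac1{4\lambda}\quad\text{for }0<\lambda\le\frac1{2Q(t)},
\qquad
\psi_X\Big(-\frac1{Q(t)}\Big)\ge2\E X-Q(t).
\end{equation}

The \emph{$t$-cells} are the cubes $w(t)(z+[0,1)^d)$, $z\in\Z^d$. For $t\ge1$ let
\[
S_t=\sup_{x,y\in[0,w(t)]^d}|F_{0,t}(x,y)|,\qquad
\underline F_t=\inf_{x,y\in[0,w(t)]^d}F_{0,t}(x,y).
\]
By (P2), any other pair of $t$-cells gives the same laws. The second scale and its ratio to the first are
\[
\Gamma(t)=\log t+\sup_{1\le s\le t}Q(s)\big(1+\log\E e^{S_s/Q(s)}\big),\qquad b(t)=\frac{\Gamma(t)}{Q(t)}\ge1.
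\]
The function $\Gamma$ is nondecreasing, and it is finite by (P5). For $t\ge1$,
\begin{equation}\label{Smom}
\E e^{\lambda S_t}\le e^{\lambda\Gamma(t)}\quad\text{for }0<\lambda\le1/Q(t),\qquad
\|S_t\|_p+\|G_t\|_p\le C_p\Gamma(t).
\end{equation}
The bound on $G_t$ follows from \eqref{mom} and $G_t\ge\int p_t(y)F_{0,t}(0,y)\,dy$.

\subsection{Free energy estimates}\label{s:est}

The estimates before Theorem \ref{t:scale} hold in every dimension. The first four are proved in Appendix \ref{s:app}.

\subsubsection{Comparison of scales}

\begin{proposition}\label{p:comp}
For $1\le s\le t$,
\begin{equation}\label{comp}
\Gamma(t)\le C\Gamma(s)+CQ(t)\log(2t/s).
\end{equation}
If $t\ge3s$ and $\frac1{2Q(t)}\le\lambda\le\frac1{Q(s)}$, then
\begin{equation}\label{FS}
\log\E e^{\lambda F_t}\ge(t-s)g(\lambda)-C\lambda\Gamma(s)-C\log(t/s).
\end{equation}
\end{proposition}

By \eqref{Qreg} and \eqref{comp}, for $K,t\ge1$,
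\begin{equation}\label{GK}
\Gamma(Kt)\le C\Gamma(t)+C\sqrt K\log(2K)\,Q(t).
\end{equation}

\subsubsection{Free energy and path fluctuations}

\begin{lemma}\label{l:start}
Let $1\le s\le r$ and $0<\lambda\le1/Q(s)$. Then $Y=\sup_x\{G_{0,r}(x)-|x|^2/s\}$ satisfies
\[
\log\E e^{\lambda Y}\le\log\E e^{\lambda G_r}+C\lambda\Gamma(s)+C\log\frac2{\lambda Q(s)}.
\]
\end{lemma}

\begin{lemma}\label{l:path}
For $1\le s\le T/3$, the polymer with horizon $T$ satisfies
\[
\int_s^{T-2s}\sE\Big[\frac{|\gamma_{u+s}-\gamma_u|^2}s+|F_{u,u+s}(\gamma_u,\gamma_{u+s})|\Big]du\le CT\,\Gamma(s).
\]
Also $\sE|\gamma_u|^2\le CT\,\Gamma(T)$ for $T/3\le u\le2T/3$.
\end{lemma}

Given $L>0$, split $e^F=e^{F^{\rm in}}+e^{F^{\rm out}}$. The first term comes from bridges that stay within $\ell^\infty$-distance $L$ of their chord, and the second from all other bridges. Both terms are shear invariant as in (P2).

\begin{lemma}\label{l:out}
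If $0<\lambda\le1$, $\lambda L^2\ge t$ and $\mathcal K\subset\R^d\times\R^d$ is bounded, then
\[
\E\sup_{\mathcal K}e^{\lambda F^{\rm out}_{0,t}}\le Ce^{-c\lambda L^2/t}\,\E\sup_{\mathcal K}e^{\lambda F_{0,t}}.
\]
\end{lemma}

\subsubsection{Right tail and nonrandom fluctuation}

The next two results are proved in Section \ref{s:tail}.

\begin{proposition}\label{p:tail}
Suppose $\Lambda<0$. For each $\delta\in(0,1)$ there is $C_\delta\ge1$ such that for $t\ge t_0$ and $a\ge C_\delta b(t)$,
\[
\P\big(\underline F_{8at}\ge(1-\delta)aQ(t)\big)\ge e^{-a}/64.
\]
\end{proposition}

\begin{proposition}\label{p:nr}
Suppose $\Lambda<0$. For $t_0\le s\le\ell$ there is $r\in[s,\ell]$ with
\[
D(r)\ge cQ(s)\log(\ell/s)-C\Gamma(s)-CQ(\ell).
\]
\end{proposition}

\subsubsection{Concentration and variance}

The central estimate is proved in Section \ref{s:growth}.

\begin{theorem}\label{t:scale}
Let $d\le2$. Then $\Lambda<0$, and there is $\chi>0$ such that for $1\le s\le t$,
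\[
\Gamma(t)\le CQ(t)\qquad\text{and}\qquad Q(t)\ge c(t/s)^\chi Q(s).
\]
\end{theorem}

\begin{corollary}\label{c:var}
Let $d\le2$. For each $M>0$, $\liminf_{t\to\infty}\P(\underline F_t\ge MQ(t))>0$. Moreover $cQ(t)\le\sigma(t)\le CQ(t)$ for all large $t$.
\end{corollary}

\begin{proof}
Fix $a\ge C_{1/2}\sup b$ with $\frac a2(8a)^{-1/2}\ge M$. The first claim follows from Proposition \ref{p:tail} at time $t/(8a)$ and \eqref{Qreg}. Since $\E F_t\le0$, it implies the lower bound on $\sigma$. The upper bound follows from \eqref{Smom}.
\end{proof}

Theorem \ref{t:sigma} follows from these two results, \eqref{Qreg} and \eqref{Smom}, because $|h_t-\Lambda t-F_t|\le C\Gamma(t)$.

\section{Local fluctuations}\label{s:local}

In Sections \ref{s:local}--\ref{s:pf2} we assume $d\le2$. We first show that the free energy profile of a polymer of any length $N\ge2t$ varies by $O(Q(t))$ over distances $w(t)$. Put
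\[
u_t(y)=F_{t,N}(y,0),\qquad M_t=\sup_y\frac{|u_t(y)-u_t(0)|}{Q(t)(1+|y|/w(t))}.
\]

\begin{proposition}\label{p:local}
For $p\ge1$ and $1\le t\le N/2$,
\[
\|M_t\|_p\le C_p\qquad\text{and}\qquad\|F_N-F_{t,N}(0,0)\|_p\le C_pQ(t).
\]
\end{proposition}

\begin{proof}
Let $0\le s\le t/2$ with $t-s\ge1$, and suppose $M_t<\infty$. Write $Q=Q(t)$, $w=w(t)$, and
\[
f(y)=\frac{u_t(wy)-u_t(0)}Q,\qquad\varepsilon(x,y)=\frac{F_{s,t}(wx,wy)}Q,\qquad
\Xi=1+\sup_{x,y}\frac{|\varepsilon(x,y)|}{(1+|x|+|y|)^{1/2}}.
\]
Theorem \ref{t:scale}, \eqref{Smom} and a union bound over pairs of $(t-s)$-cells give $\|\Xi\|_p\le C_p$. Put $A=M_t+\Xi$.

Let $\theta=\frac{N-t}{N-s}\in[\frac12,1]$ and $v=\theta\frac{t-s}t\in[\frac14,1]$. Let $\mathbf E_x$ average over a Gaussian vector $Y$ with mean $\theta x$ and covariance $v/Q$ times the identity. For $a\in[0,1]$ define
\[
\mathcal U_a=f(Y)+a\varepsilon(x,Y),\qquad\Phi_a(x)=Q^{-1}\log\mathbf E_xe^{Q\mathcal U_a},
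\]
and let $\mathbf E_{x,a}$ be the expectation tilted by $e^{Q\mathcal U_a}$. By (P1),
\[
u_s(wx)-u_t(0)=Q\Phi_1(x).
\]

Let $m=\mathbf E_{x,a}|Y-\theta x|$. We have $|\mathcal U_a|\le A(1+|x|+|Y|)$, and $\mathbf E_x\mathcal U_a\le\Phi_a(x)\le\mathbf E_{x,a}\mathcal U_a$ by Jensen's inequality. The relative entropy of the tilted law equals $Q(\mathbf E_{x,a}\mathcal U_a-\Phi_a(x))$, so it is at most $CQA(1+|x|+m)$. The entropy inequality applied to $Q|Y-\theta x|^2/4$ gives $m^2\le CA(1+|x|+m)$. Hence $m\le C(A+|x|)$. It follows that
\begin{equation}\label{Phi}
|\Phi_a(x)|\le CA(A+|x|),\quad
|\nabla\Phi_0(x)|\le C(A+|x|),\quad
|\Phi_1(x)-\Phi_0(x)|\le C\Xi(A+|x|)^{1/2}.
\end{equation}
Here we used $\nabla\Phi_0=\frac\theta v\mathbf E_{x,0}[Y-\theta x]$ and $\partial_a\Phi_a=\mathbf E_{x,a}\varepsilon(x,Y)$. The second bound for $|x|\le A$ and the first for $|x|>A$ give $|\Phi_0(x)-\Phi_0(0)|\le CA|x|$. Therefore
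\[
|u_s(wx)-u_s(0)|\le CQ\big(A|x|+\Xi A^{1/2}\big).
\]

Now take $t=Ks$ with $s\ge1$ and $K\ge2$. By \eqref{Qreg}, $\frac{Q(t)w(s)}{Q(s)w(t)}\le K^{-1/4}$, so
\[
M_s\le CK^{-1/4}(M_t+\Xi)+C\sqrt K\,\Xi\,(M_t+\Xi)^{1/2},
\]
with $C$ independent of $K$. Fix $K$ large. Then $M_s\le\frac12M_{Ks}+C\Xi^2$. When $N/(2K)<t\le N/2$, the union bound used for $\Xi$ gives $\|M_t\|_p\le C_p$ directly. Iteration proves this for all $1\le t\le N/2$.

For the second claim take $s=0$ and use $|\Phi_1(0)|\le CA^2$ from \eqref{Phi}.
\end{proof}

The effect of the noise before time $r$ on the height at time $N$ is recorded by
\[
Y_{r,N}=\E[F_N\mid\cF_{0,r}]-\E F_{N-r}.
\]
We compare it with $\bar F_r=\int_{[0,1]^d}F_{0,r}(0,y)\,dy$.

\begin{proposition}\label{p:Y}
For $c_0\le r\le N/2$,
\[
\|\bar F_r-F_r\|_2\le C,\quad\|Y_{r,N}\|_2\le CQ(r),\quad Y_{r,N}\ge\bar F_r-CQ(r),\quad\Var Y_{r,N}\ge cQ(r)^2.
\]
\end{proposition}

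\begin{proof}
The first bound is the time reversal of $\|M_1\|_2\le C$ for the horizon $r+1$. The second follows from Proposition \ref{p:local}, since $Y_{r,N}=\E[F_N-F_{r,N}(0,0)\mid\cF_{0,r}]$. Next,
\[
e^{F_N}=\int p_{r(N-r)/N}(y)\,e^{F_{0,r}(0,y)+F_{r,N}(y,0)}\,dy.
\]
Restrict the integral to $[0,1]^d$, apply Jensen's inequality and condition on $\cF_{0,r}$. This gives $Y_{r,N}\ge\bar F_r-C\log(2r)$, and $\log(2r)\le\Gamma(r)\le CQ(r)$. Finally $\bar F_r\ge\underline F_r$, so the last bound follows from the preceding two and Corollary \ref{c:var} with $M$ large.
\end{proof}

\section{Proof of Theorem \ref{t:near}}\label{s:pf1}

Let $k=N-r\in[c_0,N/2]$ and $\varrho=\Corr(F_r,F_N)$. By (P3), $\varrho\in[0,1]$. Hence
\[
(1-\varrho)\sigma(N)^2\le(1-\varrho^2)\sigma(N)^2=\inf_{a\in\R}\Var(F_N-aF_r)\le2(1-\varrho)\sigma(N)^2.
\]
By Corollary \ref{c:var} it suffices to show that the infimum is of order $Q(k)^2$.

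The time reversal of Proposition \ref{p:local} gives $\|F_N-F_r\|_2\le CQ(k)$, which is the upper bound. For the lower bound, $F_r$ is independent of $\cF_{r,N}$. So for every $a$, time reversal and Proposition \ref{p:Y} give
\[
\Var(F_N-aF_r)\ge\Var\E[F_N\mid\cF_{r,N}]=\Var Y_{k,N}\ge cQ(k)^2.
\]
This proves the theorem.\qed

\section{Proof of Theorem \ref{t:far}}\label{s:pf2}

Write $Y=Y_{r,N}$ and $Q=Q(r)$. Since $F_r$ is $\cF_{0,r}$-measurable, $\Cov(F_r,F_N)=\Cov(F_r,Y)$. By Corollary \ref{c:var} we must show that this is of order $Q^2$. The upper bound follows from the Cauchy--Schwarz inequality and Proposition \ref{p:Y}.

For the lower bound we use Hoeffding's identity
\[
\Cov(\bar F_r,Y)=\iint\big[\P(\bar F_r>x,\,Y>y)-\P(\bar F_r>x)\P(Y>y)\big]\,dx\,dy.
\]
Both variables are increasing in the noise, so the integrand is nonnegative by (P3). By Proposition \ref{p:Y}, there is a constant $M_1$ such that $\P(Y\le M_1Q)\ge\frac12$ and $Y\ge\bar F_r-M_1Q$. Put $M=2M_1+2$. If $(M-1)Q<x<MQ$ and $M_1Q<y<(M_1+1)Q$, then $\{\bar F_r>x\}\subset\{Y>y\}$. On this square the integrand equals
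\[
\P(\bar F_r>x)\,\P(Y\le y)\ge\tfrac12\P(\underline F_r\ge MQ)\ge c,
\]
by Corollary \ref{c:var}. Thus $\Cov(\bar F_r,Y)\ge cQ^2$. Replacing $\bar F_r$ by $F_r$ changes the covariance by at most $CQ$. Since $Q(r)\to\infty$, the theorem follows once $c_0$ is large.\qed

\section{Lower bounds for the right tail and the nonrandom fluctuation}\label{s:tail}

\subsection{Proof of Proposition \ref{p:tail}}

Put $\lambda=1/Q(t)$, $u=aQ(t)$ and $T=2at$. The notation $o(\cdot)$ refers to the limit $a/b(t)\to\infty$, uniformly in $t$, and all claims are made for $a/b(t)$ large. By \eqref{GK}, $\Gamma(4T)=o(u)$. Since $u\ge a/\lambda_0$, we also have $e^{-u}=o(e^{-a})$.

Let $K$ be the open cube $(-C_1w(4T),C_1w(4T))^d$, where $C_1$ is a large constant fixed in Step 1. Its volume satisfies $1\le|K|\le e^{o(u)}$. For $r\in[T,2T]$ it is covered by boundedly many $r$-cells, so \eqref{Smom} gives
\begin{equation}\label{link}
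\P\Big(\inf_{K\times K}Z_{0,r}\ge e^{-C\Gamma(4T)}\Big)\ge\tfrac12.
\end{equation}

\emph{Step 1: a large fractional moment.} For a probability measure $\mu$ on $K$, let $W^\mu_r$ be the contribution to $\iint\mu(dx)Z_{0,r}(x,y)\,dy$ from paths that stay in $K$. This is a continuous process with $W_0^\mu=1$.

Since $tg(\lambda)=1$, \eqref{FS} gives $\log\E e^{\lambda F_T}\ge2a-o(a)$. Take $L=(C_1-2)w(4T)$. By Lemma \ref{l:out} we can fix $C_1$ so that $\E e^{\lambda F^{\rm in}_{0,T}(0,y)}\ge\frac12\E e^{\lambda F_T}$ for every $y$. Now
\[
W_T^{\delta_0}\ge\int_{|y|_\infty\le w(T)}p_T(y)\,e^{F^{\rm in}_{0,T}(0,y)}\,dy,
\]
so Jensen's inequality gives $\E(W_T^{\delta_0})^\lambda\ge e^{2a-o(a)}$.

\emph{Step 2: the level $e^u$ is reached.} Let $\theta=\sup_\mu\P(\max_{r\le T}W_r^\mu\ge e^u)$. Apply the strong Markov property of the noise at the hitting times of $e^u,e^{2u},\dots$. At each of these times the normalized endpoint distribution is a probability measure on $K$. Hence $\P(W_T^{\delta_0}\ge e^{ku})\le\theta^k$, and
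\[
\E(W_T^{\delta_0})^\lambda\le\sum_{k\ge0}e^{(k+1)a}\theta^k.
\]
If $\theta\le e^{-a}/2$, the sum is at most $2e^a$, contrary to Step 1. So for some $\mu$, the hitting time $\tau$ of $e^u$ by $W^\mu$ satisfies $\P(\tau\le T)>e^{-a}/2$. On $[0,1]$, $W^\mu$ is bounded by $e^{|\Lambda|}$ times a mean one martingale, so $\P(\tau\le1)\le Ce^{-u}$. Therefore $\P(1<\tau\le T)\ge e^{-a}/4$.

\emph{Step 3: fixed time and arbitrary endpoints.} Apply \eqref{link} on the time interval $[\tau,2T]$, conditionally on the noise up to time $\tau$. With probability at least $e^{-a}/8$,
\[
\int\mu(dx)\int_K\int_KZ_{0,1}(x,z)Z_{1,2T}(z,y)\,dz\,dy\ge e^{u-o(u)}.
\]
Use (P2), (P5) with $p=4/\delta$, and a union bound over pairs of unit cubes. They show that $\sup_{K\times K}Z_{0,1}\le e^{\delta u/2}$ outside an event of probability $C(\delta)|K|^2e^{-2u}=o(e^{-a})$. Thus
\[
\P\Big(\int_K\int_KZ_{1,2T}\ge e^{(1-\delta/2)u-o(u)}\Big)\ge e^{-a}/16.
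\]
Apply \eqref{link} on the intervals $[-T,1]$ and $[2T,3T]$, whose noise is independent of this event. With probability at least $e^{-a}/64$ we get $Z_{-T,3T}\ge e^{(1-\delta)u}$ on $K\times K$. Since $p_{4T}\le1$ and $4T=8at$, this is the claim.\qed

\subsection{Proof of Proposition \ref{p:nr}}

We let the polymer try repeatedly for the event of Proposition \ref{p:tail}. The eventual gain has to be offset by the nonrandom fluctuation.

Put $\delta=(1-\lambda_0)/3$, $a=\frac12\log(\ell/s)$, $u=aQ(s)$ and $T=8as$. We may assume that $a/b(s)$ exceeds any given constant, since otherwise the claimed lower bound is negative for a suitable $C$. Then
\[
\rho:=\P(\underline F_T\ge(1-\delta)u)\ge e^{-a}/64.
\]
Let $n=\lceil\rho^{-1}\log(1/\delta)\rceil$. We have $n\rho\le C$, $n\le Ce^a$ and $(n+1)T\le se^{2a}=\ell$. Put $\bar D=\sup_{r\le\ell}D(r)$. By \eqref{mom}, for $r\le\ell$,
\[
\E G_r^+\le CQ(\ell),\qquad\E G_r^-\le\bar D+CQ(\ell).
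\]

For $1\le k\le n$, use fresh randomness to sample a point $x_k$ with density proportional to $Z_{0,kT}(0,\cdot)$. Trial $k$ \emph{succeeds} if $F_{kT,(k+1)T}(x,y)\ge(1-\delta)u$ for all $x,y\in x_k+[0,w(T)]^d$. Given $\cF_{0,kT}$ and $x_1,\dots,x_k$, this has probability $\rho$. So the first successful trial $J$ satisfies $\P(J\le n)\ge1-\delta$.

Let $V_k=G_{kT}+G_{kT,\ell}(x_k)$. By (P1), $\E e^{V_k-G_\ell}=1$. Hence
\begin{equation}\label{Vup}
\E[V_J;J\le n]\le\E G_\ell^++\E\log\Big(1+\sum_ke^{V_k-G_\ell}\Big)\le a+CQ(\ell).
\end{equation}
For a lower bound, let $\nu_k$ be the probability density proportional to $Z_{kT,(k+1)T}(x_k,\cdot)$. By Jensen's inequality,
\[
V_k\ge G_{kT}+G_{kT,(k+1)T}(x_k)+\int\nu_k(y)\,G_{(k+1)T,\ell}(y)\,dy.
\]
The first term satisfies $\E[G_{kT};J=k]\ge-\rho\,\E G_{kT}^-$. The second is at least $(1-\delta)u-C$ on $\{J=k\}$. The third has conditional mean at least $-\bar D$ given $\cF_{0,(k+1)T}$ and $x_1,\dots,x_k$, and these data determine $\{J=k\}$. Summing over $k$ and comparing with \eqref{Vup},
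\[
(1-\delta)^2u\le a+C\bar D+CQ(\ell).
\]
Since $a\le\lambda_0u=(1-3\delta)u$, we obtain $\bar D\ge cu-CQ(\ell)$. Finally $\sup_{r\le s}D(r)\le C\Gamma(s)$ and $D\ge0$, so some $r\in[s,\ell]$ has $D(r)\ge\bar D-C\Gamma(s)$.\qed

\section{Growth of the fluctuation scale}\label{s:growth}

This section proves Theorem \ref{t:scale}. Fix a base scale $t\ge1$ and a horizon $T\ge12t$. Let $U_z$, $z\in\Z^d$, be the $t$-cells. Enlarge $\sP$ by an independent time $\tau$, uniform on $[T/3,T/2]$, and define $\alpha\in\Z^d$ by $\gamma_\tau\in U_\alpha$. For an event $\cG$ put
\[
q(z)=\sP(\cG,\ \alpha=z\mid\tau,\cF_{\tau,T}),\qquad
\Pi(\cG)=\sE\sum_zq(z)^2,\qquad V=\frac{T\,\Gamma(T)}{w(t)^2}\ge1.
\]
By Lemma \ref{l:path}, $\alpha$ typically lies in a set of $O(V^{d/2})$ cells. A polymer spread evenly over these cells would have $\Pi(\cG)$ of order $V^{-d/2}$. We first improve on this value and then show that $\Pi(\cG)$ bounds the variance from below.

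\subsection{Predicting the polymer from the future noise}

\begin{lemma}\label{l:info}
For $1\le j\le n$ let $t\le s_j\le r_j\le T/12$ and $0<\lambda_j\le1/(2Q(r_j))$. Suppose the intervals $[s_j,s_j+r_j]$ do not overlap. Put
\[
I=\sum_{j=1}^n\Big[\frac{\lambda_jD(r_j)}2-C\lambda_j\Gamma(s_j)-C\log\frac2{\lambda_jQ(s_j)}-C\lambda_jr_j\frac{\Gamma(T)}T\Big],
\]
where $C$ is a sufficiently large constant. If $\sP(\cG)\ge1-\epsilon\ge\frac12$, then
\[
I\le\epsilon\log V^{d/2}+\log^+\big(V^{d/2}\Pi(\cG)\big)+C.
\]
\end{lemma}

\begin{proof}
Define
\[
Y_j(z)=\sup_x\Big\{G_{\tau+s_j,\tau+s_j+r_j}(x)-\frac{|x-w(t)z|^2}{s_j}\Big\},\qquad m_j=\log\sE e^{\lambda_jY_j(0)},
\]
and $\cY(z)=\sum_j(\lambda_jY_j(z)-m_j)-|z|^2/V$. For fixed $z$ the variables $Y_j(z)$ are independent, and their laws do not depend on $z$. So
\begin{equation}\label{Ysum}
\sE\sum_ze^{\cY(z)}\le CV^{d/2}.
\end{equation}
Lemma \ref{l:start} and \eqref{conv} give
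\begin{equation}\label{mj}
m_j\le-\tfrac12\lambda_jD(r_j)+C\lambda_j\Gamma(s_j)+C\log\frac2{\lambda_jQ(s_j)}.
\end{equation}

We next show that the deficit $D(r_j)$ is absent at the position of the polymer. For a partition $0=\tau_0<\dots<\tau_k=T$, compare the quenched law of $(\gamma_{\tau_i})_i$ with the Markov chain whose transition densities are $Z_{\tau_{i-1},\tau_i}(x,y)e^{-G_{\tau_{i-1},\tau_i}(x)}$. Relative entropy is nonnegative, so
\begin{equation}\label{chain}
\sum_{i=1}^k\big\langle G_{\tau_{i-1},\tau_i}(\gamma_{\tau_{i-1}})\big\rangle\ge G_T.
\end{equation}
Fix $j$, write $s=s_j$ and $r=r_j$, and let $v\in[0,r)$. Take $\tau_1,\dots,\tau_{k-2}$ to be the points of $v+r\Z$ in $[T/3+s,T/2+s]$, and put $\tau_{k-1}=\tau_{k-2}+r\le2T/3$. The first term of \eqref{chain} has nonpositive mean. The last has mean at most $C\Gamma(T)$, by Lemma \ref{l:path} and Lemma \ref{l:start} at scale $T/3$ with $\lambda=1/Q(T)$. Also $\E G_T\ge-C\Gamma(T)$. Integrating the remaining terms over $v$ gives
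\[
\sE\,G_{\tau+s,\tau+s+r}(\gamma_{\tau+s})\ge-Cr\,\Gamma(T)/T.
\]
Lemma \ref{l:path} also gives $\sE|\gamma_{\tau+s}-w(t)\alpha|^2\le Cs\Gamma(s)$ and $\sE|\alpha|^2\le CV$. Choosing $x=\gamma_{\tau+s_j}$ in $Y_j(\alpha)$ and using \eqref{mj}, we find
\begin{equation}\label{Ymean}
\sE\,\cY(\alpha)\ge I-C.
\end{equation}

It remains to bound this mean from above. Let $\epsilon'=\sP(\cG^c)$. Jensen's inequality on $\cG^c$ and \eqref{Ysum} give
\[
\sE[\cY(\alpha);\cG^c]\le\epsilon'\log(CV^{d/2}/\epsilon')\le\epsilon\log V^{d/2}+C.
\]
On $\cG$, Jensen's inequality gives $\sE[\cY(\alpha);\cG]\le2\log^+\big(2\sE[e^{\cY(\alpha)/2};\cG]\big)$. Each $\cY(z)$ is determined by $\tau$ and $\cF_{\tau,T}$. So by the Cauchy--Schwarz inequality and \eqref{Ysum},
\[
\sE[e^{\cY(\alpha)/2};\cG]=\sE\sum_zq(z)e^{\cY(z)/2}\le\big(CV^{d/2}\Pi(\cG)\big)^{1/2}.
\]
Together with \eqref{Ymean}, these bounds prove the lemma.
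\end{proof}

\subsection{Variance lower bound}

\begin{lemma}\label{l:var}
Suppose $\Lambda<0$. Given $b_0\ge1$ and $\epsilon\in(0,\frac12]$, there are $a\ge1$ and $c_*>0$ with the following property. Let $t_*\ge t_0$ satisfy $b(t_*)\le b_0$, and let $t=8at_*$ and $T\ge12t$. Then there is an event $\cG$ with $\sP(\cG)\ge1-\epsilon$ and
\[
\Var G_T\ge c_*\frac Tt\,Q(t)^2\,\Pi(\cG).
\]
\end{lemma}

\begin{proof}
Put $u=aQ(t_*)$. By \eqref{GK}, $\Gamma(t)/u\to0$ as $a\to\infty$, uniformly over $t_*$ with $b(t_*)\le b_0$. Define $\alpha'$ by $\gamma_{\tau-t}\in U_{\alpha'}$, and let
\[
\cG=\big\{F_{\tau-t,\tau}(\gamma_{\tau-t},\gamma_\tau)\le u/4,\ \ |\alpha-\alpha'|\le J\big\}.
\]
By Lemma \ref{l:path}, $\sP(\cG^c)\le C\Gamma(t)/u+Cb(t)/J^2$. Choose $a\ge4C_{1/4}b_0$ and then $J$ so large that this is at most $\epsilon$ and $u\ge Q(t)$. In the rest of the proof, constants may depend on $b_0$ and $\epsilon$.

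Fix the value of $\tau$, and write $F=F_{\tau-t,\tau}$. For $\mathbf z=(z',z)$ with $|z-z'|\le J$, put
\[
q(\mathbf z)=\sP(\cG,\ (\alpha',\alpha)=\mathbf z\mid\tau,\cF_{\tau,T}),\qquad
A_{\mathbf z}=\{F^{\rm in}\ge u/2\text{ on }U_{z'}\times U_z\},
\]
where $F^{\rm in}$ is defined with $L=J'w(t)$. By Lemma \ref{l:out} with $\lambda=1/Q(t)$, the probability that $F^{\rm out}\ge0$ somewhere on $U_{z'}\times U_z$ is at most $Ce^{b(t)-cJ'^2}$. Fix $J'$ so that this is at most $e^{-a}/128$. Since $e^{3u/4}-1\ge e^{u/2}$, Proposition \ref{p:tail} with $\delta=1/4$ shows that the events $A_{\mathbf z}$ have a common probability $\rho\ge e^{-a}/128$. They are increasing and $\cF_{\tau-t,\tau}$-measurable. Each is independent of all but boundedly many of the others, because $\varphi$ has compact support.

We have
\[
e^{G_T}=\iint Z_{0,\tau-t}(0,x)\,p_t(y-x)\,e^{F(x,y)}\,e^{G_{\tau,T}(y)}\,dx\,dy.
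\]
Define $G^{\mathbf z}$ by the same formula, with $F$ replaced by $\max(F,u/2)$ on $U_{z'}\times U_z$. Then $G^{\mathbf z}$ is increasing in the noise and equals $G_T$ on $A_{\mathbf z}$. By Jensen's inequality,
\[
G^{\mathbf z}-G_T\ge\frac u4\big\langle\ind\{\cG,\ (\alpha',\alpha)=\mathbf z\}\big\rangle.
\]
Therefore (P3) gives
\begin{equation}\label{infl}
\E\big[G_T(\ind_{A_{\mathbf z}}-\rho)\mid\cF_{\tau,T}\big]\ge\rho\,\E[G^{\mathbf z}-G_T\mid\cF_{\tau,T}]\ge\frac{\rho u}4q(\mathbf z).
\end{equation}

Let $X=\sum_{\mathbf z}q(\mathbf z)(\ind_{A_{\mathbf z}}-\rho)$ and $\Delta_\tau=\E[G_T\mid\cF_{\tau-t,T}]-\E[G_T\mid\cF_{\tau,T}]$. The variable $X$ is $\cF_{\tau-t,T}$-measurable and centered given $\cF_{\tau,T}$. By \eqref{infl} and bounded dependence,
\[
\E[\Delta_\tau X]=\E[G_TX]\ge cu\,\E\sum_{\mathbf z}q(\mathbf z)^2,\qquad\E X^2\le C\,\E\sum_{\mathbf z}q(\mathbf z)^2.
\]
Each $q(z)$ is a sum of boundedly many $q(\mathbf z)$. The Cauchy--Schwarz inequality now gives $\E\Delta_\tau^2\ge cQ(t)^2\,\E\sum_zq(z)^2$. The martingale increments $\Delta_\tau$ are orthogonal along each progression of step $t$, so $\int_{T/3}^{T/2}\E\Delta_\tau^2\,d\tau\le t\Var G_T$. This proves the lemma.
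\end{proof}

\subsection{Very strong disorder}

The lattice version of the next statement is due to \cite{CV,Lac}. For our model it follows quickly from Lemma \ref{l:info}.

\begin{proposition}\label{p:vsd}
If $d\le2$, then $\Lambda<0$.
\end{proposition}

\begin{proof}
Suppose $\Lambda=0$. Then $g\equiv0$ and $Q\equiv2$, and \eqref{comp} gives $\Gamma(T)\le C\log(2T)$. Take the base scale $t=1$. For a probability measure $\nu$ let
\[
\mathcal E(\nu)=\beta^2\int\Big(\int\varphi(x-z)\,\nu(dx)\Big)^2dz.
\]
The spatial covariance of the noise is nonnegative, and it is positive near the origin. Subdividing the cells into small cubes therefore gives $\mathcal E(\nu)\ge c\sum_z\nu(U_z)^2$.

Let $\nu_s$ be the endpoint law of the polymer with horizon $s$. It\^o's formula gives $D(\ell)=\frac12\int_0^\ell\E\,\mathcal E(\nu_s)\,ds$. By Jensen's inequality,
\[
\E\int\frac{|x|^2}{4s}\,\nu_s(dx)\le\E\log\int e^{|x|^2/4s}Z_{0,s}(0,x)\,dx+D(s)\le C+D(s).
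\]
So for $s\ge1$, half the mean mass of $\nu_s$ lies in at most $Cs(1+D(s))$ cells. Hence $(1+D(s))D'(s)\ge c/s$, and $1+D(\ell)\ge c\sqrt{\log\ell}$.

Now let $\nu'_s$ be the conditional law of $\gamma_s$ given $\cF_{s,T}$. The Malliavin derivative of $G_T$ at $(s,z)$ is $\beta\langle\varphi(\gamma_s-z)\rangle$. The Clark--Ocone formula, with time reversed, thus gives $\Var G_T=\int_0^T\E\,\mathcal E(\nu'_s)\,ds$. For the sure event $\cG$ we obtain $\Pi(\cG)\le C\Gamma(T)^2/T$. Apply Lemma \ref{l:info} with $\epsilon=0$, $n=1$, $s_1=1$, $r_1=\ell$, $\lambda_1=\frac14$ and $T=\ell^2$. For large $\ell$ it gives $D(\ell)\le C+C\log\Gamma(T)\le C\log\log\ell$, a contradiction.
\end{proof}

\subsection{Growth from one good scale}

By \eqref{comp} we can fix $R\ge2$ such that, for $s\ge1$,
\begin{equation}\label{rec}
Q(s')=RQ(s)\quad\Longrightarrow\quad b(s')\le\tfrac12b(s)+C\log(s'/s).
\end{equation}
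In this situation $s'\ge4s$, by \eqref{Qreg}.

\begin{proposition}\label{p:growth}
Let $d\le2$. There is a constant $C_1$ with the following property. For every $b_0\ge1$ there is $C(b_0)$ such that, whenever $t_0\le t_*\le\ell$ and $b(t_*)\le b_0$,
\[
\log\frac\ell{t_*}\le C_1\log\frac{Q(\ell)}{Q(t_*)}+C(b_0).
\]
\end{proposition}

It is essential that $C_1$ does not depend on $b_0$.

\begin{proof}
For the moment let $t\in[t_0,\ell)$ be arbitrary, and put
\[
\kappa=\log\frac\ell t,\qquad\omega=\log\frac{Q(\ell)}{Q(t)},\qquad L=12(b(t)+\kappa),\qquad T=L\ell.
\]
By \eqref{comp}, $\Gamma(\ell)\le CLQ(\ell)$. Then \eqref{GK} gives
\begin{equation}\label{top}
\Gamma(T)\le CLQ(\ell).
\end{equation}

\emph{Step 1: choice of scales.} For $i\ge1$ let $v_i$ be the first time at which $Q$ equals $R^iQ(t)$, and retain those $v_i$ that are smaller than $\ell$. There are at most $\omega/\log R$ of them. Summing \eqref{rec} gives $\sum_ib(v_i)\le b(t)+C\kappa$.

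Let $m$ be an integer, to be chosen below. Take the residue class of $i$ modulo $m$ that contributes least to this sum. Let $s_2<\dots<s_n$ be the retained $v_i$ in that class, possibly none, and put $s_1=t$ and $s_{n+1}=\ell$. Then
\begin{equation}\label{scales}
Q(s_{j+1})\le R^mQ(s_j),\qquad\sum_{j=1}^nb(s_j)\le2b(t)+\frac{C\kappa}m,\qquad n\le1+C\omega.
\end{equation}
Apply Proposition \ref{p:nr} on $[s_j,s_{j+1}/2]$ for $j<n$, and on $[s_n,\ell]$. We obtain $r_j\in[s_j,s_{j+1}]$ such that the intervals $[s_j,s_j+r_j]$ do not overlap and
\[
D(r_j)\ge cQ(s_j)\log(s_{j+1}/s_j)-C\Gamma(s_j)-CQ(s_{j+1}).
\]
Put $\lambda_j=R^{-m}/(2Q(s_j))$, which is at most $1/(2Q(r_j))$. Since $r/Q(r)$ is increasing, $\lambda_jr_j\le\ell/Q(\ell)$. So $\lambda_jr_j\Gamma(T)/T\le C$ by \eqref{top}. By \eqref{scales}, the quantity $I$ of Lemma \ref{l:info} satisfies
\[
I\ge R^{-m}\Big(c\kappa-\frac{C\kappa}m-Cb(t)\Big)-Cm(1+\omega).
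\]
Fix $m$ large. Then, with $c_1\in(0,1]$ and $C$ independent of $t$, $\ell$ and $b_0$,
\begin{equation}\label{Ilow}
I\ge c_1\kappa-Cb(t)-C\omega.
\end{equation}

\emph{Step 2: comparison with the variance.} Apply Lemma \ref{l:var} with $\epsilon=c_1/2$, and take $t=8at_*$ and $\cG$ from that lemma. Both $t/t_*$ and $b(t)$ are bounded in terms of $b_0$. In particular, there is nothing to prove if $\ell\le t$. Because $d\le2$,
\[
V^{d/2}\le V=\frac Tt\,\frac{\Gamma(T)}{Q(t)}.
\]
The factor $T/t$ cancels against the one in Lemma \ref{l:var}. Since $\Var G_T\le C\Gamma(T)^2$, we get
\[
V^{d/2}\Pi(\cG)\le C(b_0)\big(\Gamma(T)/Q(t)\big)^3.
\]
By \eqref{top}, $\log(\Gamma(T)/Q(t))\le\omega+\log L+C$ and $\log V\le\kappa+\omega+2\log L+C$. Lemma \ref{l:info} and \eqref{Ilow} now give
\[
c_1\kappa\le\tfrac12c_1\kappa+C\omega+C\log L+C(b_0).
\]
Finally $C\log L\le\frac14c_1\kappa+C(b_0)$. Hence $\kappa\le C_1\omega+C(b_0)$, which implies the claim.
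\end{proof}

\subsection{Proof of Theorem \ref{t:scale}}

Proposition \ref{p:vsd} gives $\Lambda<0$. Proposition \ref{p:growth} with $t_*=t_0$ shows that $Q(t)\to\infty$. Put $v_0=t_0$, and for $i\ge1$ let $v_i$ be the first time at which $Q$ equals $R^iQ(t_0)$. If $b(v_i)\le b_0$, then \eqref{rec} and Proposition \ref{p:growth} give, for every $n$,
\[
\sum_{k=1}^nb(v_{i+k})\le b_0+C\log\frac{v_{i+n}}{v_i}\le C_2n+C'(b_0),
\]
where $C_2$ does not depend on $b_0$.

Take $b_0=\max\{b(t_0),C_2+1\}$ and fix $n\ge C'(b_0)$. Call $i$ \emph{good} if $b(v_i)\le b_0$. The index $0$ is good. By the display, each good index $i$ is followed by a good index $i+k$ with $1\le k\le n$, and $v_{i+k}/v_i\le C$ by Proposition \ref{p:growth}. So every $t\ge t_0$ lies in $[v_i,Cv_i]$ for some good $i$, and \eqref{comp} gives $b(t)\le C$.

Proposition \ref{p:growth} now applies at every $t_*\ge t_0$ with the same constants. It gives the growth of $Q$ with $\chi=1/C_1$. Times in $[1,t_0]$ affect only the constants.\qed

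\begin{remark}\label{r:highd}
The restriction $d\le2$ enters only through Propositions \ref{p:vsd} and \ref{p:growth}. Let $d\ge3$, and assume that $\Lambda<0$ and that $g(2\lambda)\le Cg(\lambda)$ for $0<\lambda\le\frac12$. Then $g>0$ on $(0,1]$ and the ratios $v_{i+1}/v_i$ are bounded. By \eqref{rec} and \eqref{comp} the conclusion of Theorem \ref{t:scale} holds, and with it all the results of Section \ref{s:main}. We do not prove this doubling property for $d\ge3$.
\end{remark}

\appendix

\section{Proofs of the free energy estimates of Section \ref{s:est}}\label{s:app}

In this appendix $w=w(s)$, and $U_i$, $i\in\Z^d$, are the $s$-cells. For a time interval $I$ of length $s$ and an arbitrary time interval $J$, define
\[
\zeta_I(i,j)=w^d\sup_{U_i\times U_j}Z_I,\qquad\pi_J(i,j)=w^{-d}\int_{U_i}\int_{U_j}Z_J.
\]
On $U_i\times U_j$ we have $|x-y|^2\ge\frac12w^2|i-j|^2-dw^2$. So for $0<\lambda\le1/Q(s)$, \eqref{Smom} gives
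\begin{equation}\label{zeta}
\E\zeta_I(i,j)^\lambda\le e^{C\lambda\Gamma(s)}e^{-\lambda Q(s)|i-j|^2/4}.
\end{equation}
In the other direction,
\begin{equation}\label{low}
\inf_{U_i\times U_i}Z_I\ge w^{-d}e^{-S_{I,i}-CQ(s)},
\end{equation}
where $S_{I,i}=\sup_{U_i\times U_i}|F_I|$ has the law of $S_s$. By Jensen's inequality, $\E e^{-\lambda S_{I,i}}\ge e^{-\lambda\Gamma(s)}$.

\subsection{Proof of Proposition \ref{p:comp}}

\emph{Step 1: stepping back.} Let $t\ge3s$, and put $I=[0,s]$, $J=[s,t-s]$ and $I'=[t-s,t]$. For $x\in U_i$ and $y\in U_j$, (P1) and \eqref{low} give
\begin{equation}\label{back}
F_{0,t}(x,y)\ge\log\pi_J(i,j)+\frac{|x-y|^2}{2t}-S_{I,i}-S_{I',j}-CQ(s).
\end{equation}
Take $x=wi$ and $y=wj$. By independence and (P2),
\begin{equation}\label{pi}
\E\pi_J(i,j)^\lambda\le e^{C\lambda\Gamma(s)}e^{-\lambda w^2|i-j|^2/2t}\,\E e^{\lambda F_t}.
\end{equation}
If $\lambda\ge1/(2Q(t))$, then $\lambda Q(s)\ge\frac12\sqrt{s/t}$. The Gaussian factors in \eqref{zeta} and \eqref{pi} then have sums over $j$ at most $(t/s)^C$.

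Cut $[0,n(t-s)]$ into intervals of alternating lengths $s$ and $t-2s$. Decompose $e^{G_{n(t-s)}}$ according to the cells visited at the cut times. Each term is at most an alternating product of independent factors $\zeta$ and $\pi$. Subadditivity of $x^\lambda$ yields
\[
\E e^{\lambda G_{n(t-s)}}\le\big(e^{C\lambda\Gamma(s)}(t/s)^C\,\E e^{\lambda F_t}\big)^n.
\]
Letting $n\to\infty$ proves \eqref{FS}.

\emph{Step 2: one pair of endpoints.} Put $\Delta=\Gamma(s)+Q(t)\log(t/s)$. Since $g\ge0$, \eqref{FS} gives $\psi_{F_t}(1/(2Q(t)))\ge-C\Delta$. The first part of \eqref{conv} then gives $\E F_t\ge-C\Delta$, and the second gives
\begin{equation}\label{neg}
\E e^{-\lambda F_t}\le e^{C\lambda\Delta}\qquad\text{for }0<\lambda\le1/Q(t).
\end{equation}

\emph{Step 3: all endpoints.} Let $t\ge5s$ and $\lambda=1/Q(t)$. The cube $[0,w(t)]^d$ is covered by at most $(t/s)^C\le e^{C\lambda\Delta}$ cells $U_i$, all contained in $[0,2w(t)]^d$. For $x\in U_i$ and $y\in U_j$ in these cells, both $w^dp_t(y-x)$ and $w^dp_{t-2s}(y-x)$ are at least $e^{-C\Delta}$.

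Jensen's inequality and \eqref{neg} at time $t-2s\ge3s$ therefore give $\E\pi_J(i,j)^{-\lambda}\le e^{C\lambda\Delta}$. By \eqref{back} and independence, summing over the pairs of cells, we get $\E e^{-\lambda\underline F_t}\le e^{C\lambda\Delta}$. For the supremum we use
\[
e^{F_{0,t}(x,y)}\le e^{C\Delta}\sum_{i',j'}\zeta_I(i,i')\,\pi_J(i',j')\,\zeta_{I'}(j',j).
\]
With \eqref{zeta}, \eqref{pi} and \eqref{mom}, this gives $\E\sup e^{\lambda F_{0,t}}\le e^{C\lambda\Delta}$, the supremum being over $x,y\in[0,w(t)]^d$. Hence
\begin{equation}\label{one}
Q(t)\big(1+\log\E e^{S_t/Q(t)}\big)\le C\Gamma(s)+CQ(t)\log(2t/s).
\end{equation}

For $s\le t<5s$, the bound \eqref{one} follows from the case just proved, with $t/5$ in place of $s$, if $t\ge5$. It follows from (P5) if $t<5$. The right side of \eqref{one} increases with $t$, and $\log t\le\Gamma(s)+\log(t/s)$. This proves \eqref{comp}.\qed

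\subsection{Proof of Lemma \ref{l:start}}

Let $I=[0,s]$ and $m_j=w^{-d}\int_{U_j}e^{G_{s,r}(y)}\,dy$. By \eqref{low}, $e^{G_{0,r}(wj)}\ge e^{-S_{I,j}-CQ(s)}m_j$. Independence gives $\E m_j^\lambda\le e^{C\lambda\Gamma(s)}\E e^{\lambda G_r}$. Also
\[
e^Y\le e^{dQ(s)}\sum_{i,j}e^{-Q(s)|i|^2/2}\,\zeta_I(i,j)\,m_j.
\]
Raise this to the power $\lambda$, take expectations and use \eqref{zeta}. Each of the two Gaussian sums is at most $C(\lambda Q(s))^{-d/2}$.\qed

\subsection{Proof of Lemma \ref{l:path}}

Let $0=\tau_0<\dots<\tau_n=T$ have all gaps in $[s,2s]$, and put
\[
\Sigma=\sum_{k=1}^n\Big[\frac{|\gamma_{\tau_k}-\gamma_{\tau_{k-1}}|^2}{8s}+|F_{\tau_{k-1},\tau_k}(\gamma_{\tau_{k-1}},\gamma_{\tau_k})|\Big].
\]
The quantity $e^{G_T}\langle e^\Sigma\rangle$ is the integral of a product of $n$ independent kernels. Each is bounded by $s^{-d/2}e^{2|F(x,y)|-|x-y|^2/8s}$, with $F$ taken over the corresponding interval. Let $\lambda=1/(2Q(2s))$. Then $\lambda Q(s)\ge\frac13$, and $\Gamma(2s)\le C\Gamma(s)$ by \eqref{GK}. Bound each kernel by its supremum on pairs of cells, as in \eqref{zeta}, and sum over the cells. This gives
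\[
\E G_T+\sE\Sigma\le\lambda^{-1}\log\E\big(e^{G_T}\langle e^\Sigma\rangle\big)^\lambda\le Cn\Gamma(s).
\]
By subadditivity $D(T)\le Cn\Gamma(s)$, so $\sE\Sigma\le Cn\Gamma(s)$.

For the first claim, use the interior points $v,v+s,\dots$ that are at most $T-s$, and integrate over $v\in[s,2s)$. For the second, use the partition $\{0,u,T\}$ with $s=T/3$.\qed

\subsection{Proof of Lemma \ref{l:out}}

Let $B$ be the bridge minus its chord, and let $c_2=1-2^{-1/4}$. For each dyadic subinterval of $[0,t]$ of length $2^{-k}t$, $k\ge0$, consider the $2d$ tent functions $\phi$ on that interval whose value at the midpoint is $\pm c_22^{-k/4}L$ times a coordinate vector. They satisfy $\|\dot\phi\|_2^2=4c_2^22^{k/2}L^2/t$.

Suppose $\int\dot\phi\cdot dB\le\|\dot\phi\|_2^2$ for all these tents. Then every midpoint displacement of $B$ at level $k$ has $\ell^\infty$-norm at most $c_22^{-k/4}L$, and so $\sup|B|_\infty\le L$. Consequently
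\[
\ind\{\sup|B|_\infty>L\}\le\sum_\phi\exp\Big(\int\dot\phi\cdot dB-\|\dot\phi\|_2^2\Big).
\]
The Cameron--Martin formula now gives $e^{F^{\rm out}}\le\sum_\phi e^{-\|\dot\phi\|_2^2/2}e^{F^\phi}$, where $F^\phi$ is computed with $B+\phi$ in place of $B$. By (P2), $F^\phi$ has the law of $F_{0,t}$ as a field in $(x,y)$. The lemma follows, because
\[
\sum_{k\ge0}2^{k+1}d\,\exp\big(-2c_2^22^{k/2}\lambda L^2/t\big)\le Ce^{-c\lambda L^2/t}
\]
when $\lambda L^2\ge t$.\qed

\end{document}
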